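\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CCC}{\mathscr C}
\newcommand{\DDD}{\mathscr D}
\newcommand{\A}{\mathbf A}
\newcommand{\MM}{\mathbb M}
\newcommand{\Uu}{\mathcal U}
\newcommand{\ind}{\perp}
\newcommand{\eps}{\varepsilon}
\newcommand{\code}[1]{\ulcorner #1\urcorner}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\wcol}{wcol}
\DeclareMathOperator{\WR}{WReach}

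\title{First-order interpretations of sparse classes\\ in arbitrary arity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gajarsk\'y et al.\ proved that a class of graphs is a first-order transduction of a class of bounded expansion exactly when it has low shrubdepth covers. They left open the case of relational structures, and the case of nowhere dense classes. We prove that their characterization holds over every finite relational signature, and we add a characterization by obstructions. We also prove the nowhere dense counterpart, again in every arity: the covers then have subpolynomial size, and half-graphs are the only obstruction. Both results rest on one structure theorem. Every monadically stable class of relational structures is bi-interpretable, without parameters, with a nowhere dense class of colored graphs.
\end{abstract}

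\section{Introduction}

Much of what is known about first-order logic on finite structures comes from decompositions of sparse graphs. Classes of \emph{bounded expansion} and \emph{nowhere dense} classes~\cite{Sparsity} admit many such decompositions, which lead for instance to efficient model checking~\cite{GKS}. A dense structure may share these benefits if it is a logical image of a sparse graph. One would therefore like to recognize such images by their own combinatorial properties.

\medskip\noindent\textbf{Transductions and covers.}
A \emph{transduction} copies and colors its input and then defines new relations by first-order formulas. Transductions of classes of bounded expansion are said to have \emph{structurally bounded expansion}, and transductions of nowhere dense classes are \emph{structurally nowhere dense}. Gajarsk\'y, Kreutzer, Ne\v set\v ril, Ossona de Mendez, Pilipczuk, Siebertz and Toru\'nczyk~\cite{SBE} showed that a class of graphs has structurally bounded expansion if and only if it has \emph{low shrubdepth covers}. This means that for each $p$, every graph in the class has a bounded family of induced subgraphs of bounded shrubdepth such that any $p$ vertices lie in one of them. Their paper ends with two structural problems: to treat relational structures in place of graphs, and to treat nowhere dense classes in place of classes of bounded expansion.

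\medskip\noindent\textbf{Later work on graphs.}
Further decompositions for graph classes of structurally bounded expansion were found in~\cite{Lacon,Bushes}. All these classes are \emph{monadically stable}, that is, they do not transduce all half-graphs. Dreier, Gajarsk\'y and Pilipczuk~\cite{DGP} identified them as the monadically stable graph classes all of whose transductions have linear neighborhood complexity.

On the nowhere dense side, Dreier et al.~\cite{Bushes} constructed shrubdepth covers of size $O(n^\eps)$ for structurally nowhere dense graph classes. Braunfeld et al.~\cite{Horizons} showed that such covers characterize monadic stability among hereditary graph classes. The sparse graphs produced in~\cite{Horizons} are only \emph{almost} nowhere dense, so this does not give the converse to the result of~\cite{Bushes}. That converse is the \emph{sparsification conjecture}; see~\cite{MS} for an account.

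\medskip\noindent\textbf{Higher arities.}
The usual reductions from structures to graphs do not help here. The Gaifman graph loses information, and the incidence graph of even the full ternary relation contains large subdivided cliques. Monadic stability in higher arities has been characterized through flips~\cite{PT,Elef}, but these characterizations do not provide a sparse preimage.

\medskip\noindent\textbf{Our contributions.}
We solve the two problems of~\cite{SBE} together. Let $\CCC$ be a class of structures over any finite relational signature.
\begin{itemize}
\item $\CCC$ has structurally bounded expansion if and only if it has low shrubdepth covers, if and only if it transduces neither all half-graphs nor a biclique-free class of unbounded average degree (Theorem~\ref{thm:be}).
\item $\CCC$ is structurally nowhere dense if and only if its hereditary closure has shrubdepth covers of size $O(n^\eps)$, if and only if it is monadically stable (Theorem~\ref{thm:nd}).
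\end{itemize}
Behind both is Theorem~\ref{thm:skeleton}, which assigns to each member of a monadically stable class a \emph{canonical} sparse graph of almost linear size. The graph and the structure define each other by fixed formulas, without parameters or auxiliary choices. The proof uses forking. It builds on the work of Baldwin and Shelah~\cite{BS} and of Braunfeld and Laskowski~\cite{BL1}. Forking was used earlier to obtain canonical decompositions of graphs by Ohlmann et al.~\cite{Canon}.

\medskip\noindent\textbf{Organization.}
Section~\ref{sec:prelim} fixes notation and lists the results we quote. Section~\ref{sec:main} states the theorems and derives the two characterizations from statements proved in Sections~\ref{sec:covers}--\ref{sec:nd}. Sections~\ref{sec:alg} and~\ref{sec:concl} contain an algorithmic consequence and some questions. Two lemmas marked with $(\star)$ follow known arguments and are proved in the appendix.

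\section{Preliminaries}\label{sec:prelim}

\subsection{Structures, logic, and transductions}

All members of a class have the same finite relational signature. They are finite; infinite structures occur only as models of the theory of a class. We write $V(\A)$ for the universe of $\A$, $|\A|$ for its size, and $\A[U]$ for the substructure induced by $U$. A class is \emph{hereditary} if it is closed under induced substructures. \emph{Colors} are unary predicates.

A \emph{transduction} works in three steps. It takes a fixed number of disjoint copies of the input, marking each copy and linking the copies of each element. It then adds a fixed number of colors in an arbitrary way. Finally it applies a \emph{simple interpretation}: one formula selects the new universe, and further formulas define the new relations. A class $\CCC$ \emph{transduces} $\DDD$ if one transduction produces every member of $\DDD$, up to isomorphism, from a member of $\CCC$. This relation is transitive.

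\subsection{Shrubdepth}

A \emph{tree model} of depth $h$ with $m$ labels on a set $V$ consists of a labeling $V\to\{1,\dots,m\}$ and equivalence relations ${\sim_0}\supseteq\dots\supseteq{\sim_h}$ on $V$, where $\sim_0$ has one class and $\sim_h$ is equality. The \emph{pattern} of a tuple records the labels of its entries and, for each $\ell$, which entries are $\sim_\ell$-related. We have a tree model \emph{of a structure} $\A$ if $V=V(\A)$ and membership in each relation of $\A$ depends only on the pattern. A class has \emph{bounded shrubdepth} if its members have tree models with bounded $h$ and $m$. This is the definition of Ganian et al.~\cite{Shrub}, who also proposed it for relational structures. It passes to induced substructures.

\subsection{Sparse graphs}

A graph class is \emph{weakly sparse} if it excludes some $K_{t,t}$ as a subgraph. Given a class and a number $r$, consider the graphs that have a subdivision, with paths of length at most $r$, contained in a member of the class. The class has \emph{bounded expansion} if for each $r$ these graphs have bounded average degree. It is \emph{nowhere dense} if for each $r$ they do not include all cliques.

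We write $N_r[v]$ for the ball of radius $r$ around $v$. Given a linear order on $V(G)$, the set $\WR_r[v]$ consists of those $u$ that are least on some path of length at most $r$ from $v$ to $u$. The minimum over all orders of $\max_v|\WR_r[v]|$ is $\wcol_r(G)$. The empty graph has \emph{$r$-splitter rank} $0$. A graph $G$ has $r$-splitter rank at most $\ell+1$ if every nonempty subset $X$ of a ball of radius $r$ has a vertex $s_X$ such that $G[X\setminus\{s_X\}]$ has rank at most $\ell$.

\begin{fact}\label{fact:sparse}
\leavevmode
\begin{enumerate}[(a),nosep]
\item Classes of bounded expansion have bounded degeneracy and bounded star chromatic number. Bounded expansion and nowhere denseness are preserved by taking depth-$1$ minors~\cite{Sparsity}.
\item In a nowhere dense class, for all $r$ and $\eps>0$, an $n$-vertex graph $G$ has $O(n^{1+\eps})$ edges and $\wcol_r(G)=O(n^\eps)$~\cite{Sparsity}. For nonempty $X\subseteq V(G)$ there are $O(|X|^{1+\eps})$ sets of the form $N(v)\cap X$~\cite{NC}. The $r$-splitter rank is bounded~\cite{GKS}.
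\item If a class does not have bounded expansion, then for some $k\ge0$ its members contain, as induced subgraphs, the $k$-subdivisions of graphs of unbounded average degree~\cite{Dvorak}.
\item For all $s$ and $d$, every $K_s$-free graph of large enough minimum degree has an induced bipartite subgraph of minimum degree at least $d$~\cite{KLST}.
\end{enumerate}
\end{fact}

\subsection{Monadic stability}

The \emph{half-graph} of order $n$ has vertices $a_1,\dots,a_n,b_1,\dots,b_n$ and edges $a_ib_j$ for $i\le j$. A class is \emph{monadically stable} if it does not transduce the class of all half-graphs. Equivalently, every expansion by colors of every model of its theory is stable; see~\cite{BS,BL2,PT}. Nowhere dense classes, and hence their transductions, are monadically stable~\cite{AA}.

We write $B\ind_A C$ for forking independence. In a stable theory, independence over a model is the same as finite satisfiability. The dichotomy of~\cite[Theorem~1.1]{BL1} therefore takes the following form.

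\begin{fact}\label{fact:dich}
In a monadically stable theory, let $M$ be a model, let $\bar b\ind_M\bar c$, and let $a$ be a single element. Then $a\bar b\ind_M\bar c$ or $\bar b\ind_M a\bar c$.
\end{fact}

\section{Main results}\label{sec:main}

\begin{definition}
A class of structures has \emph{structurally bounded expansion} if some graph class of bounded expansion transduces it. It is \emph{structurally nowhere dense} if some nowhere dense graph class transduces it.
\end{definition}

\begin{definition}
A \emph{$p$-cover} of $\A$ is a family $\Uu_\A$ of subsets of $V(\A)$ such that any $p$ elements lie in a common member. Suppose that for every $p$ the structures $\A\in\CCC$ have $p$-covers for which the class $\{\A[U]:\A\in\CCC,\ U\in\Uu_\A\}$ has bounded shrubdepth. We say that $\CCC$ has \emph{low shrubdepth covers} if these can be chosen with $|\Uu_\A|=O_p(1)$, and \emph{subpolynomial shrubdepth covers} if they can be chosen with $|\Uu_\A|=O_{p,\eps}(|\A|^\eps)$ for all $\eps>0$.
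\end{definition}

\begin{theorem}\label{thm:be}
For a class $\CCC$ of relational structures, the following are equivalent.
\begin{enumerate}[(1),nosep]
\item $\CCC$ has structurally bounded expansion.
\item $\CCC$ has low shrubdepth covers.
\item $\CCC$ is monadically stable, and every weakly sparse graph class that it transduces has bounded average degree.
\item There are a transduction $\mathsf S$, a simple interpretation $\mathsf I$, and colored graphs $H(\A)\in\mathsf S(\A)$ forming a class of bounded expansion, such that $\mathsf I(H(\A))=\A$ for all $\A\in\CCC$.
\end{enumerate}
\end{theorem}

For graphs, the equivalence of (1), (2) and (4) is the result of~\cite{SBE}. Condition (3) is a duality statement of the kind proposed in~\cite{GPT}. It follows from the neighborhood complexity condition of~\cite{DGP}, as shown there, so that characterization extends to all arities too.

\begin{theorem}\label{thm:nd}
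For a class $\CCC$ of relational structures, the following are equivalent.
\begin{enumerate}[(1),nosep]
\item $\CCC$ is structurally nowhere dense.
\item The hereditary closure of $\CCC$ has subpolynomial shrubdepth covers.
\item $\CCC$ is monadically stable.
\end{enumerate}
\end{theorem}

The next theorem supplies the sparse graphs in both cases. An \emph{interpretation} is meant here in the general sense: the vertices of each color are the classes of a definable equivalence relation on a definable set of tuples, and the edges are definable.

\begin{theorem}\label{thm:skeleton}
Let $\CCC$ be a monadically stable class of relational structures. There are a parameter-free interpretation $H$ and a simple interpretation $\mathsf I$ such that $\{H(\A):\A\in\CCC\}$ is a nowhere dense class of colored graphs and $\mathsf I(H(\A))=\A$ for all $\A\in\CCC$. Moreover, $|H(\A)|=O_\eps(|\A|^{1+\eps})$ for all $\eps>0$.
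\end{theorem}

We call $H(\A)$ the \emph{skeleton} of $\A$. It is built in Section~\ref{sec:skeleton} by repeatedly adding new elements, such as the pairs of a definable biclique-free relation or the members of a definable family of almost disjoint sets. The edges come from definable biclique-free relations. The new elements inherit the dichotomy of Fact~\ref{fact:dich}, which makes the graph nowhere dense. We then show that forking is connectivity in this graph, and deduce that the graph determines the type of every tuple.

Four more statements are needed.

\begin{lemma}\label{lem:covers}
If a class of structures has low shrubdepth covers, then so does every class that it transduces.
\end{lemma}

\begin{proposition}\label{pro:coding}
If $\CCC$ satisfies condition (3) of Theorem~\ref{thm:be}, then one transduction produces $H(\A)$ from $\A$ for all $\A\in\CCC$, and the skeletons form a class of bounded expansion.
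\end{proposition}

\begin{proposition}\label{pro:nd}
Let $\DDD$ be a nowhere dense class of colored graphs and let $\mathsf J$ be a simple interpretation that keeps the whole universe. Then $\mathsf J(\DDD)$ has subpolynomial shrubdepth covers.
\end{proposition}

\begin{lemma}[$\star$]\label{lem:horizon}
Every hereditary class of structures with subpolynomial shrubdepth covers is monadically stable.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:be}]
Graph classes of bounded expansion have low shrubdepth covers~\cite{SBE}, so Lemma~\ref{lem:covers} gives (1)$\Rightarrow$(2). Assume (2), and let $\DDD$ be a graph class transduced by $\CCC$. By Lemma~\ref{lem:covers} it has low shrubdepth covers. By~\cite{SBE} it has structurally bounded expansion, so it is not the class of all half-graphs, and it has bounded expansion if it is weakly sparse. This gives (3). Theorem~\ref{thm:skeleton} and Proposition~\ref{pro:coding} give (3)$\Rightarrow$(4), and (4)$\Rightarrow$(1) is immediate.
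\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nd}]
A class transduces its hereditary closure, so we may assume that $\CCC$ is hereditary. The implication (1)$\Rightarrow$(3) is~\cite{AA}, (3)$\Rightarrow$(1) follows from Theorem~\ref{thm:skeleton}, and (2)$\Rightarrow$(3) is Lemma~\ref{lem:horizon}. For (3)$\Rightarrow$(2), apply Proposition~\ref{pro:nd} to the skeletons and to the formulas by which $\mathsf I$ defines its relations. Intersect the resulting covers with $V(\A)$. They are subpolynomial in $|\A|$, because $|H(\A)|$ is polynomial in $|\A|$.
\end{proof}

\section{Proof of Lemma~\ref{lem:covers}\quad{\normalfont\itshape\normalsize(transductions preserve covers)}}\label{sec:covers}

In a tree model, an existential quantifier only needs to inspect a bounded number of candidates for each free variable.

\begin{lemma}\label{lem:witness}
Let $\A$ have a tree model of depth $h$ with $m$ labels. Let $R$ be a relation of $\A$ of arity $k+1\ge2$, and let $R'=\{\bar a:\exists b\ R(\bar a,b)\}$.
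\begin{enumerate}[(a),nosep]
\item The expansion $(\A,R')$ has a tree model of depth $h$ whose number of labels is bounded in terms of $h,m,k$.
\item There are sets $S_v\ni v$ of size at most $1+hm(k+1)$, for $v\in V(\A)$, such that every $\bar a\in R'$ has a witness $b\in S_{a_1}\cup\dots\cup S_{a_k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\ell<h$, an \emph{$\alpha$-child} of a $\sim_\ell$-class $X$ is a $\sim_{\ell+1}$-class inside $X$ that contains an element labeled $\alpha$. Let $b$ be an element outside $\bar a$ with label $\alpha$, and let $\ell$ be largest such that the $\sim_\ell$-class $X$ of $b$ meets $\bar a$. For fixed $\bar a$, the pattern of $(\bar a,b)$ is determined by $(\ell,X,\alpha)$. A triple $(\ell,X,\alpha)$ with $X$ meeting $\bar a$ arises from some $b$ exactly when $X$ has an $\alpha$-child disjoint from $\bar a$.

For (a), add the following to the label of each $v$, for all $\ell<h$ and $\alpha$: the number of $\alpha$-children of its $\sim_\ell$-class, truncated at $k+1$, and whether $v$ lies in one of them. The new pattern of $\bar a$ determines which old patterns of tuples $(\bar a,b)$ occur, and hence whether $\bar a\in R'$.

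For (b), for each $(\ell,X,\alpha)$ pick an element labeled $\alpha$ in each of $k+1$ different $\alpha$-children of $X$, or in all of them if there are fewer. Let $S_v$ consist of $v$ and the elements picked for the classes containing $v$. If some $\alpha$-child of $X$ avoids $\bar a$, then one from which we picked an element does.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:covers}]
Low shrubdepth covers survive adding colors, adding relations defined without quantifiers, forgetting relations, and taking induced substructures. For copying, replace each set of a cover by the union of its copies, record the copy in the label, and give the tree model one more level. By induction on formulas, which we may assume to have a free variable, it remains to handle the addition of a projection $R'$ of a relation $R$ of arity $k+1\ge2$.

Take bounded $(k+1)$-covers of bounded shrubdepth. Apply Lemma~\ref{lem:witness}(b) to each of their members, and let $S_v$ be the union of the sets obtained for $v$. Then $|S_v|\le c$ for a constant $c$. Each tuple of $R$ lies in a member of the cover, so each $\bar a\in R'$ has a witness in $\bigcup_iS_{a_i}$.

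We now transfer covers as in~\cite{SBE}. Given $p$, take bounded $cp$-covers $\Uu_\A$ of bounded shrubdepth, and put $W_U=\{v:S_v\subseteq U\}\subseteq U$ for $U\in\Uu_\A$. These sets form a $p$-cover. On $W_U$, the relation $R'$ agrees with the projection of $R$ computed inside $\A[U]$. So the structures $(\A,R')[W_U]$ have bounded shrubdepth by Lemma~\ref{lem:witness}(a).
\end{proof}

\section{Proof of Theorem~\ref{thm:skeleton}\quad{\normalfont\itshape\normalsize(the skeleton of a monadically stable class)}}\label{sec:skeleton}

Fix a monadically stable class $\CCC$, and let $T$ be the set of sentences true in all its members.

\subsection{Constructible sets}

A \emph{$0$-definable set} is given by a formula and a definable equivalence relation on its solutions, both without parameters. In each model of $T$ it denotes the set of equivalence classes. Relations and partial functions between such sets are $0$-definable if they are given by formulas without parameters. A $0$-definable family of sets is itself a $0$-definable set, in which two indices are identified when they describe the same member.

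\begin{definition}
A $0$-definable relation $L\subseteq P\times Q$ is \emph{thin} if for some $t$, in no model of $T$ does $L$ contain a product of two $t$-element sets. A $0$-definable family of subsets of $P$ is \emph{almost disjoint} if for some $t\ge1$, in every model of $T$, its members have at least $2t$ elements and distinct members share fewer than $t$ elements. The \emph{constructible} sets form the least collection that contains the universe $V$ and also contains
\begin{enumerate}[(C1),nosep]
\item every thin relation between two constructible sets;
\item every almost disjoint family of subsets of a constructible set;
\item the image of every constructible set under a $0$-definable partial function.
\end{enumerate}
\end{definition}

Graphs of $0$-definable partial functions are thin. So is the membership relation of an almost disjoint family. Call a finite list of constructible sets and of thin relations between them a \emph{frame}. A frame turns each $\A\in\CCC$ into a binary structure on the disjoint union of these sets, each marked by a color.

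\begin{proposition}\label{pro:frame}
\leavevmode
\begin{enumerate}[(a),nosep]
\item For every frame, the Gaifman graphs of the resulting binary structures form a nowhere dense class.
\item For some frame containing $V$, each relation of $\A$ is defined in the resulting binary structure by a formula independent of $\A\in\CCC$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:skeleton}]
Take the frame from (b). For each of its relations $L$, add two copies of $L$ with new colors, and replace every pair $(a,b)\in L$ by the path $a,(a,b)_1,(a,b)_2,b$. Let $H(\A)$ be the resulting colored graph. It again comes from a frame, so these graphs form a nowhere dense class by (a). Part (b) gives $\mathsf I$.

By induction, every constructible set has size $O_\eps(|\A|^{1+\eps})$. For (C1) and (C2), apply (a) and Fact~\ref{fact:sparse}(b) to the thin relation and to the membership relation, respectively. Rule (C3) does not increase the size.
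\end{proof}

\subsection{Tools from stability theory}

Let $\MM$ be a monster model of an arbitrary completion of $T$. We work in $\MM^{\rm eq}$, and all parameter sets are countable. We choose $\MM$ special and of a suitable size, so that $\MM^{\rm eq}$ and its reducts are $\aleph_2$-saturated and strongly $\aleph_2$-homogeneous~\cite[Section~10.4]{Hodges}. A finite model is its own monster model, and all its elements are algebraic.

Adding a sentence true in $\MM$ as a conjunct to a formula changes nothing in $\MM$, and makes the formula define the empty set wherever the sentence fails. So it is enough to check in $\MM$ that a relation is thin or a partial function, or that a family is almost disjoint.

A set is \emph{closed} if it is algebraically closed in $\MM^{\rm eq}$. Types over closed sets are stationary and definable. We use the calculus of forking and the following standard facts; see~\cite[Chapter~1]{Pillay}.
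\begin{enumerate}[(S1)]
\item For closed $M$, the \emph{canonical base} $E=\Cb(c/M)\subseteq M$ is definably closed. An automorphism fixes $E$ pointwise if and only if it fixes the global nonforking extension of $\tp(c/M)$. The type $\tp(c/E)$ is stationary. For $A\subseteq M$ we have $c\ind_AM$ if and only if $E\subseteq\acl(A)$. The set $E$ is contained in the definable closure of any infinite Morley sequence of $\tp(c/M)$.
\item A type is \emph{minimal} if it is not algebraic but all its forking extensions are. This is preserved by nonforking extensions and restrictions. Every nonalgebraic type has a minimal extension over a closed set.
\item If $A$ consists of the first $\omega$ terms of an indiscernible sequence of tuples, then the later terms are independent over $A$. An entry of a later term lies in $\acl(A)$ only if it is constant along the sequence.
\item For a formula $\phi(x,\bar y)$, let $\mathcal S_\phi$ be the closure of the family of all sets $\phi(a,\MM)$ under pointwise convergence. This is the space of global $\phi$-types, and it has finite Cantor--Bendixson rank.
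\end{enumerate}

\subsection{Points and adjacency}

A \emph{point} is an element of $\MM^{\rm eq}$ that belongs to a constructible set. Two elements $a,b$ of $\MM^{\rm eq}$ are \emph{adjacent} if $(a,b)$ belongs to a thin relation. A \emph{path} is a finite sequence of points in which consecutive terms are adjacent.

\begin{lemma}\label{lem:adj}
Elements $a,b$ are adjacent if and only if for every $A$ with $a\ind_Ab$, one of $a,b$ lies in $\acl(A)$.
\end{lemma}

\begin{proof}
Suppose that $a\ind_Ab$ with $A$ closed and $a,b\notin A$. Take conjugates $a_0,a_1,\dots$ of $a$ and $b_0,b_1,\dots$ of $b$ over $A$, all independent over $A$. They are distinct, and $\tp(a_ib_j)=\tp(ab)$ by stationarity. Thus no thin relation contains $(a,b)$.

Conversely, suppose that no formula in $\tp(ab)$ is thin. Compactness and Ramsey's theorem give an indiscernible sequence $(a_i,b_i)_{i<\omega+2}$ in which the $a_i$ are distinct, the $b_i$ are distinct, and $\tp(a_ib_j)=\tp(ab)$ for all $i,j$. We may assume that $(a_\omega,b_{\omega+1})=(a,b)$. By (S3), $a$ and $b$ are independent and nonalgebraic over the first $\omega$ terms.
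\end{proof}

Call a set $K\subseteq\MM^{\rm eq}$ \emph{indivisible} if for all $A,B,C\subseteq\MM^{\rm eq}$,
\[
B\ind_AC\quad\Longrightarrow\quad KB\ind_AC\ \text{ or }\ B\ind_AKC .
\]
We describe the conclusion by saying that $K$ can be \emph{placed} on one of the two sides. If $K$ is indivisible, then so is every subset of $\acl(K)$. Any two elements $a,b$ of an indivisible set are adjacent, because $a\ind_Ab$ then implies $b\ind_Ab$ or $a\ind_Aa$.

\begin{lemma}\label{lem:point}
Every point is indivisible.
\end{lemma}

\begin{proof}
Let $B\ind_AC$, and first let $a\in V$. By extension we may enlarge $B$ and $C$, keeping them independent, so that each is definable over its elements from $V$. Choose a model $M$ with $A\subseteq M^{\rm eq}$ and $M\ind_AaBC$. Then $B\ind_MC$. By Fact~\ref{fact:dich} and finite character we have, say, $aB\ind_MC$. Transitivity gives $aB\ind_AC$.

We continue by induction on constructible sets. For a pair $(a,b)$ as in (C1), place $a$ and then $b$. If they land on different sides, then $a\ind_Ab$. By Lemma~\ref{lem:adj} one of them is in $\acl(A)$, and it can be moved to the other side. For a member $z$ of a family as in (C2), place $2t$ of its elements one by one. Some $t$ of them land on the same side, and $z$ is definable over these. Case (C3) is clear.
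\end{proof}

\begin{corollary}\label{cor:trivial}
Let $A$ be closed.
\begin{enumerate}[(a),nosep]
\item The ends of a path that avoids $A$ are dependent over $A$.
\item If $b_1,\dots,b_k$ are points and $a\ind_Ab_i$ for each $i$, then $a\ind_Ab_1\dots b_k$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Consecutive points are dependent by Lemma~\ref{lem:adj}. Dependence is transitive on points: if $a\ind_Ac$, then placing $b$ gives $b\ind_Ac$ or $a\ind_Ab$.

(b) Suppose that $a\ind_AB$ and $a\ind_Ab$, and place $b$. Either $a\ind_AbB$, or $ab\ind_AB$. In the second case transitivity also gives $a\ind_AbB$. Now use induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:frame}(a)]
Suppose that the graphs contain subdivisions of all cliques with paths of length at most $r$. By compactness and Ramsey's theorem, some monster model has an indiscernible sequence $(a_i)_{i<\omega_1}$ of distinct elements of one set of the frame, joined pairwise by internally disjoint paths of the graph. The set $A=\acl(\{a_i:i<\omega\})$ is countable. So for some $\omega\le i<j$ the path between $a_i$ and $a_j$ avoids $A$. But $a_i\ind_Aa_j$ by (S3), contradicting Corollary~\ref{cor:trivial}(a).
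\end{proof}

\subsection{Minimal types}

The next lemma is our source of new points and new adjacencies.

\begin{lemma}\label{lem:minimal}
Let $c$ be a point and $M$ a closed set such that $\tp(c/M)$ is minimal. Let $E=\Cb(c/M)$.
\begin{enumerate}[(a),nosep]
\item The set $\{c\}\cup E$ is indivisible.
\item Every point $b\in\acl(cM)\setminus M$ is adjacent to $c$.
\item Every element of $E$ is a point.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $B\ind_AC$. Place the terms of a Morley sequence of $\tp(c/M)$ one by one. Infinitely many land on the same side, so by (S1) we have, say, $EB\ind_AC$. If $cEB\ind_AC$, we are done. Otherwise $c\notin\acl(A)$, and $EB\ind_AcC$ by Lemma~\ref{lem:point}. Then $c\notin\acl(AE)$, so $c\ind_EA$ by minimality. Hence $\tp(c/\acl(AE))$ has canonical base $E$. It does not fork over $A$, so $E\subseteq\acl(A)$. Therefore $B\ind_AcEC$.

(b) We have $c\ind_EM$; place $b$. The case $c\ind_EbM$ would give $c\ind_Mb$ and thus $b\in M$. So $cb\ind_EM$. Then $b\ind_{cE}M$, whence $b\in\acl(cE)$. Now apply (a).

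(c) Enumerate $E$ as $\bar e$, and let $\pi(x,\bar z)=\tp(c,\bar e)$. We first show:
\begin{equation}\label{eq:rigid}
\text{if $\pi(x,\bar e')$ and $\pi(x,\bar e'')$ have infinitely many common solutions, then $\bar e'=\bar e''$.}
\end{equation}
By saturation, some common solution lies outside $\acl(\bar e'\bar e'')$. Both types are stationary and minimal, so they have the same global nonforking extension. An automorphism taking $\bar e'$ to $\bar e''$ fixes this extension. It therefore fixes its canonical base $\bar e'$ pointwise, which proves~\eqref{eq:rigid}.

Fix $q\in E$ and a constructible set $P$ containing $c$. By~\eqref{eq:rigid} and compactness there are a number $t$ and a formula $\theta(x,z)\in\pi$ implying $x\in P$, with the following property. The finite tuple of variables $z$ includes the variable for $q$, and any two values of $z$ with $t$ common solutions $x$ agree in that coordinate. Let $z_0$ be the subtuple of $\bar e$ corresponding to $z$. By (a), $c$ and $z_0$ are adjacent. So after strengthening $\theta$ and increasing $t$, we may assume that $\theta$ contains no product of two $t$-element sets.

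For a set $F$ of values of $z$, let $N(F)=\bigcap_{z\in F}\theta(\MM,z)$. The set $N(\{z_0\})$ is infinite. Choose $F_0\ni z_0$ maximal such that $N(F_0)$ is infinite; necessarily $|F_0|<t$. By saturation there is $s\ge t$ such that $|N(F_0\cup\{z\})|<s$ for all $z\notin F_0$. Let $Z$ be the family of all sets $N(F)$ where
\[
|F|=|F_0|,\qquad |N(F)|\ge2s,\qquad |N(F\cup\{z\})|<s\ \text{ for all }z\notin F .
\]
This family is $0$-definable and contains $N(F_0)$. Two different such sets $F,F'$ satisfy $|N(F)\cap N(F')|<s$, because $F'$ has an element outside $F$. So $Z$ is almost disjoint, and $N(F)$ determines $F$. All tuples in $F$ agree in the coordinate for $q$. This gives a $0$-definable function on $Z$ that maps $N(F_0)$ to $q$. By (C2) and (C3), $q$ is a point.
\end{proof}

\subsection{Forking is connectivity}

Let $X$ be a set of tuples definable with parameters, let $\code X$ be its canonical parameter, and let $A$ be closed. By definability of $\tp(\code X/A)$, there is an $A$-definable set $X^A$ such that
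\[
\bar b\in X^A\iff\bar b\in X\qquad\text{whenever }\bar b\ind_A\code X .
\]
It is unique, since every type over $A$ has a realization independent from $\code X$. Its canonical parameter lies in $\Cb(\code X/A)$. For closed $A\subseteq M$ we have
\begin{equation}\label{eq:tower}
(X^M)^A=X^A ,
\end{equation}
because both sides agree with $X$ on all $\bar b$ with $\bar b\ind_AM\code X$.

\begin{lemma}\label{lem:walk}
Let $a$ be a point, $\phi(x,\bar y)$ a formula, and $B$ a closed set. There are sets $X_0,\dots,X_m\in\mathcal S_\phi$ with canonical parameters $a_0,\dots,a_m$, and closed sets $M_0,\dots,M_{m-1}\supseteq B$, such that
\begin{enumerate}[(a),nosep]
\item $X_0=\phi(a,\MM)$ and $a_m\in B$;
\item $\tp(a_j/M_j)$ is minimal and $X_{j+1}=X_j^{M_j}$, for $j<m$;
\item $a,a_0,\dots,a_m$ is a path, and all $X_j$ contain the same tuples from $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
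The element $a_0\in\dcl(a)$ is a point adjacent to $a$. As long as $a_j\notin B$, choose $M_j$ by (S2) and define $X_{j+1}$ by (b). Then $a_{j+1}\in\Cb(a_j/M_j)$, so by Lemma~\ref{lem:minimal} it is a point adjacent to $a_j$. The sets $X_j$ and $X_{j+1}$ agree on tuples from $M_j$, which gives (c).

Given finitely many tuples, choose a conjugate $X'$ of $X_j$ over $M_j$ such that $\code{X'}$ is independent from them over $M_j$. Then $X'$ agrees with $X_{j+1}$ on these tuples. Also $X'\ne X_{j+1}$, since $X'$ is not $M_j$-definable. So $X_{j+1}$ is an accumulation point of conjugates of $X_j$. Hence it lies in $\mathcal S_\phi$ and has larger Cantor--Bendixson rank than $X_j$. By (S4) the process stops.
\end{proof}

We will use the following observation twice. Suppose that $\phi(x,\bar y)$ has at most $N$ solutions in the variable $y_i$ for any values of the other variables. Then every set in $\mathcal S_\phi$ obeys the same bound, because a violation involves only $N+1$ tuples.

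The next lemma is an analogue of Ivanov's description of forking in superflat graphs~\cite{Ivanov}. Przybyszewski and Toru\'nczyk~\cite{PT} describe forking over a model in a monadically stable graph as connectivity for a relation that depends on the model. Here one adjacency relation serves all closed sets.

\begin{lemma}\label{lem:conn}
Two points are dependent over a closed set $A$ if and only if they are joined by a path that avoids $A$.
\end{lemma}

\begin{proof}
One direction is Corollary~\ref{cor:trivial}(a). Let $a,b$ be dependent over $A$; in particular $a,b\notin A$. There are a formula $\phi$ and a tuple $\bar u$ from $A$ such that $(b,\bar u)$ belongs to $X_0=\phi(a,\MM)$ but not to $X_0^A$. Apply Lemma~\ref{lem:walk} with $B=\acl(Ab)$. Each $X_j$ contains $(b,\bar u)$, whereas $X_j^A$ does not, since it equals $X_0^A$ by~\eqref{eq:tower}. So no $X_j$ is $A$-definable. We obtain a path avoiding $A$ from $a$ to a point $a'\in\acl(Ab)$.

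Choose a formula $\psi(y,x,\bar z)$ and a tuple $\bar v$ from $A$ such that $\psi(b,a',\bar v)$ holds and $\psi$ has at most $N$ solutions $x$ for all $y,\bar z$. Apply Lemma~\ref{lem:walk} to $b$, $\psi$ and $\acl(Aa')$, obtaining sets $Y_j$. Each $Y_j$ contains $(a',\bar v)$, and contains at most $N$ tuples of the form $(x,\bar v)$. Thus $a'\in\acl(A\code{Y_j})$, and so $\code{Y_j}\notin A$. We obtain a path avoiding $A$ from $b$ to a point $b'$ that is interalgebraic with $a'$ over $A$.

Finally choose a closed $M\supseteq A$ with $\tp(a'/M)$ minimal. Then $b'\in\acl(a'M)\setminus M$, so $a'$ and $b'$ are adjacent by Lemma~\ref{lem:minimal}(b).
\end{proof}

\subsection{Thin relations determine all types}

\begin{lemma}\label{lem:rigid}
Let $\sigma$ be a permutation of the points that maps every thin relation between constructible sets onto itself. Then $\tp(\sigma\bar a)=\tp(\bar a)$ for every finite tuple $\bar a$ of points.
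\end{lemma}

\begin{proof}
The map $\sigma$ preserves adjacency and nonadjacency. It preserves the type of each single point, since $0$-definable subsets of the diagonal are thin. It also commutes with $0$-definable functions between constructible sets. Call a tuple \emph{bad} if $\sigma$ changes its type.

\begin{claim}\label{cl:local}
On the points of an indivisible set $K$, the map $\sigma$ agrees with an automorphism of $\MM^{\rm eq}$.
\end{claim}

We may assume that $K$ is closed. Two points of $K$ are adjacent, so by (C1) their pair is again a point of $K$. By iteration, every finite tuple of points of $K$ is obtained from a single point by $0$-definable functions. Hence it is not bad, and the claim follows by homogeneity.

\begin{claim}\label{cl:move}
If $(a,\bar b)$ is bad, then $(a',\bar b)$ is bad for some point $a'\in\acl(\bar b)$. Moreover, $a'$ can be chosen so that each $b_i$ that is algebraic over the other entries of $(a,\bar b)$ is algebraic over the other entries of $(a',\bar b)$.
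\end{claim}

Choose $\phi$ such that $\phi(a,\bar b)$ holds and $\phi(\sigma a,\sigma\bar b)$ fails. By strengthening $\phi$ we may assume that, for each $b_i$ as in the statement, $\phi$ has boundedly many solutions in that coordinate for any values of the others. Apply Lemma~\ref{lem:walk} with $B=\acl(\bar b)$, and write $X_j=\phi_j(a_j,\MM)$. Each $X_j$ contains $\bar b$ and obeys the same bounds as $\phi$. We show by induction that $\phi_j(\sigma a_j,\sigma\bar b)$ fails. Then $a'=a_m$ is as required.

For $j=0$, the pair $(a,a_0)$ is not bad, so $\phi_0(\sigma a_0,\MM)=\phi(\sigma a,\MM)$. For the step from $j$ to $j+1$, let $E=\acl(\Cb(a_j/M_j))$. Then $a_{j+1}\in E$, and $X_j^E=X_{j+1}^E=X_{j+1}$ by~\eqref{eq:tower}. By Lemma~\ref{lem:minimal}(a) and Claim~\ref{cl:local}, some automorphism $\tau$ agrees with $\sigma$ on $a_j$ and on all points of $E$. The permutation $\rho=\tau^{-1}\sigma$ fixes these points, and it preserves adjacency and nonadjacency.

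Each $b_i$ lies in $M_j$, so $a_j\ind_Eb_i$. Thus no path avoiding $E$ joins $a_j$ to $b_i$, and consequently none joins $a_j$ to $\rho b_i$. By Lemma~\ref{lem:conn} and Corollary~\ref{cor:trivial}(b), we get $a_j\ind_E\rho\bar b$. As $X_j^E=X_{j+1}$, this yields
\[
\phi_j(a_j,\rho\bar b)\iff\phi_{j+1}(a_{j+1},\rho\bar b).
\]
Applying $\tau$ gives $\phi_j(\sigma a_j,\sigma\bar b)\iff\phi_{j+1}(\sigma a_{j+1},\sigma\bar b)$. This proves Claim~\ref{cl:move}.

\medskip
Suppose now that there is a bad tuple, and take one of least length, which is at least $2$. Apply Claim~\ref{cl:move} to each coordinate in turn. We get a bad tuple $\bar a$ of the same length in which every entry is algebraic over the others.

Some two entries of $\bar a$ are adjacent. If $\bar a$ lies in $\acl(\emptyset)$, this holds by Lemma~\ref{lem:adj}. Otherwise choose a closed $M$ with $\tp(\bar a/M)$ minimal. Some entry $c$ lies outside $M$. As $c$ is algebraic over the other entries, a second entry $b$ lies outside $M$. The type $\tp(\bar a/cM)$ forks over $M$, so it is algebraic. Hence $\tp(c/M)$ is minimal and $b\in\acl(cM)\setminus M$, and Lemma~\ref{lem:minimal}(b) applies.

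Replace the two adjacent entries by their pair, which is a point. Since $\sigma$ commutes with the projections, the result is a shorter bad tuple, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:frame}(b)]
Let $\mathcal L$ be the many-sorted language with a sort for each constructible set and a symbol for each thin relation between them. Suppose that tuples $\bar a$ and $\bar a'$, from the universes of two models of $T$, satisfy the same $\mathcal L$-formulas. The models are elementarily equivalent, since each sentence $\chi$ is recorded by the thin relation $x=y\wedge\chi$. So we may assume that both tuples lie in one monster model.

By homogeneity, an automorphism of its $\mathcal L$-reduct maps $\bar a$ to $\bar a'$. Equality between overlapping constructible sets is thin, so this automorphism is a well-defined permutation of the points. Lemma~\ref{lem:rigid} gives $\tp(\bar a)=\tp(\bar a')$.

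Thus the $\mathcal L$-type of a tuple determines which of the original relations it satisfies. By compactness, each of these finitely many relations is equivalent modulo $T$ to an $\mathcal L$-formula. The sorts and symbols in these formulas, together with $V$, form the required frame.
\end{proof}

\section{Proof of Proposition~\ref{pro:coding}\quad{\normalfont\itshape\normalsize(transducing the skeleton)}}\label{sec:coding}

In this section $\CCC$ satisfies condition (3) of Theorem~\ref{thm:be}.

\begin{lemma}\label{lem:upgrade}
Every weakly sparse graph class $\DDD$ transduced by $\CCC$ has bounded expansion.
\end{lemma}

\begin{proof}
Otherwise Fact~\ref{fact:sparse}(c) gives a number $k$ and graphs $F$ of unbounded average degree whose $k$-subdivisions are induced subgraphs of members of $\DDD$. So $\CCC$ transduces the graphs $F$. If $k=0$, they are weakly sparse. If $k\ge1$, then $\CCC$ even transduces all their subgraphs. These do not include all half-graphs, so again the graphs $F$ are weakly sparse. This contradicts (3).
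\end{proof}

Call a $0$-definable set $P$ \emph{coded} if, after each $\A\in\CCC$ is suitably colored with a bounded number of colors, $P$ is covered by the images of boundedly many partial functions $V\to P$ defined by fixed formulas. Using more colors to restrict the domains, we obtain a definable bijection between $P$ and a subset of boundedly many copies of $V$. A transduction can therefore use the elements of coded sets as vertices, color them arbitrarily, and evaluate any fixed formula on them.

\begin{lemma}\label{lem:coded}
Every constructible set is coded.
\end{lemma}

\begin{proof}
The universe is coded, and (C3) preserves being coded.

For (C1), let $L\subseteq P\times Q$ be thin, with $P,Q$ coded. The bipartite graphs with sides $P,Q$ and edge set $L$ are weakly sparse and transduced by $\CCC$. By Lemma~\ref{lem:upgrade} they have star colorings with boundedly many colors. Every edge then has the form $uv$, where $v$ is the only neighbor of $u$ of its color. For each color, map $u$ to the edge leading to its unique neighbor of that color, when there is one. These functions cover $L$.

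For (C2), let $Z$ be an almost disjoint family of subsets of a coded set $P$, with parameter $t$. By Proposition~\ref{pro:frame}(a), the incidence graphs of $P$ and $Z$ form a nowhere dense class. The difficulty is that so far we can color $P$ but not $Z$. All bounds below are independent of $\A\in\CCC$.

\smallskip\noindent\emph{Step 1: auxiliary graphs.}
For $Y\subseteq P$, let $\Gamma(Y)$ be the graph on $Y$ in which two elements are joined if both belong to some $z\in Z$ with $|z\cap Y|\le2t$. This is a variant of the Delaunay graphs used in conflict-free coloring~\cite{ELRS}. The class $\CCC$ transduces these graphs. We check that they are weakly sparse.

Suppose that $\Gamma(Y)$ contains $K_{s,s}$, and fix a witness $z$ for each of its edges. Each $z$ witnesses at most $4t^2$ edges. Choose $s'$ vertices at random on each side. Two distinct edges span at least three vertices, so the expected number of surviving pairs of edges with the same witness is at most $4t^2s^2(s'/s)^3$. If $s>4t^2s'^3$, this is less than $1$, and the incidence graph contains the $1$-subdivision of $K_{s',s'}$. That is impossible for large $s'$.

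By Lemma~\ref{lem:upgrade}, the graphs $\Gamma(Y)$ have bounded expansion. Let $d$ bound their degeneracy.

\smallskip\noindent\emph{Step 2: keys.}
Order $P$ as $y_1,\dots,y_n$, choosing from the last element to the first, so that $y_i$ has degree at most $d$ in $\Gamma(\{y_1,\dots,y_i\})$. The \emph{key} $K(z)$ of $z\in Z$ consists of the elements of $z$ in positions $t+1,\dots,2t$ when $z$ is listed in this order. If $y_i\in K(z)$, then the first $t$ elements of $z$ are neighbors of $y_i$ in $\Gamma(\{y_1,\dots,y_i\})$, and they determine $z$. So each element lies in at most $\binom dt$ keys. Hence $Z$ splits into boundedly many subfamilies, in each of which the keys are pairwise disjoint.

Fix one such subfamily $Z_0$. Let $D$ be the graph on $Z_0$ in which distinct $z,z'$ are joined if $z\cap K(z')\ne\emptyset$ or $z'\cap K(z)\neq\emptyset$.

\smallskip\noindent\emph{Step 3: coding an independent set.}
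Let $Z_1$ be an independent set of $D$, and let $Y$ be the union of its keys. For $z\in Z_1$ we have $z\cap Y=K(z)$, so these keys are cliques of $\Gamma(Y)$. Contracting them gives a depth-$1$ minor of $\Gamma(Y)$, which has bounded chromatic number. Color it properly, and give each element of $Y$ the color of its key.

Now a member $z$ of $Z$ belongs to $Z_1$ if and only if $z\cap Y$ consists of exactly $t$ elements, all of one color. Indeed, $t$ such elements form a clique of $\Gamma(Y)$, so they lie in a single key $K(z')$ with $z'\in Z_1$, and then $z=z'$. Thus a fixed formula with boundedly many colors defines the surjection $Y\to Z_1$ that maps each element to the member of $Z_1$ containing it. Its fibers are the keys.

\smallskip\noindent\emph{Step 4: few independent sets suffice.}
The graph $D$ is a depth-$1$ minor of the incidence graph, with branch sets $\{z\}\cup K(z)$. So the graphs $D$ are weakly sparse. If their degeneracy were unbounded, Fact~\ref{fact:sparse}(d) would give induced bipartite subgraphs of unbounded minimum degree. Applying Step~3 to both sides shows that $\CCC$ transduces these subgraphs, contradicting (3). So $D$ has bounded chromatic number. Applying Step~3 to each color class of each $Z_0$ shows that $Z$ is coded.
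\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:coding}]
The vertex set of the skeleton is a finite disjoint union of constructible sets, and its edges are $0$-definable. By Lemma~\ref{lem:coded}, a transduction produces it. The skeletons are nowhere dense, hence weakly sparse, so they have bounded expansion by Lemma~\ref{lem:upgrade}.
\end{proof}

\section{Proof of Proposition~\ref{pro:nd}\quad{\normalfont\itshape\normalsize(covers from nowhere dense classes)}}\label{sec:nd}

As in the binary case~\cite{Bushes}, we combine small separators with locality. We find the separators in a random forest of bounded height, built from the clusters that~\cite{GKS} associates with a weak coloring order.

\begin{lemma}\label{lem:clusters}
Let $r,p\ge1$ and $R=3\cdot5^{p-1}r$. Let $G$ be a graph with $\wcol_R(G)\le w$, where $w\ge2$. There is a random family of disjoint nonempty vertex sets, called \emph{clusters}, each contained in a ball of radius $R$, with the following property. For every set $A$ of at most $p$ vertices, with probability at least $\delta=p^{-1}(4w)^{-p}$, each ball $N_r[a]$ with $a\in A$ lies in a cluster.
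\end{lemma}

\begin{proof}
Fix an order witnessing $\wcol_R(G)\le w$. Choose $\rho$ uniformly from $\{r,5r,\dots,5^{p-1}r\}$, and select each vertex independently with probability $1/w$. Assign each $v$ to the least selected vertex in $\WR_{2\rho}[v]$, if there is one. The clusters are the nonempty fibers of this assignment.

Given $A$, there are a value of $\rho$ and a set $A'\subseteq A$ such that the elements of $A'$ are at pairwise distance more than $4\rho$, and each $N_r[a]$ with $a\in A$ lies in some $N_\rho[a']$ with $a'\in A'$. To find them, start with $\rho=r$ and $A'=A$. While two elements of $A'$ are too close, discard one and multiply $\rho$ by $5$. This happens at most $p-1$ times. Condition on this value of $\rho$.

For $a\in A'$ let $u_a$ be the least vertex of $N_\rho[a]$. For each $v\in N_\rho[a]$, the set $\WR_{2\rho}[v]$ contains $u_a$, and all its smaller elements belong to $\WR_{3\rho}[a]$. Also $u_b\notin\WR_{3\rho}[a]$ for $b\in A'\setminus\{a\}$. With probability at least $w^{-p}(1-1/w)^{pw}\ge(4w)^{-p}$, all the $u_a$ are selected and no other vertex of $\bigcup_{a\in A'}\WR_{3\rho}[a]$ is. In that case all of $N_\rho[a]$ is assigned to $u_a$, for each $a\in A'$.
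\end{proof}

We write $\equiv_q$ for agreement on formulas of quantifier rank at most $q$. The next lemma is a form of Gaifman locality.

\begin{lemma}[$\star$]\label{lem:local}
For all $q,k$ there is $Q=Q(q,k)\ge q$, independent of the number of colors, such that the following holds. Let $\bar a_1,\dots,\bar a_m$ and $\bar a_1',\dots,\bar a_m'$, where $m\ge1$, be tuples of total length at most $k$ in colored graphs $G$ and $G'$, respectively. Suppose that in each graph the tuples are at pairwise distance more than $Q$, and that $(G,\bar a_i)\equiv_Q(G',\bar a_i')$ for all $i$. Then $(G,\bar a_1\dots\bar a_m)\equiv_q(G',\bar a_1'\dots\bar a_m')$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pro:nd}]
Let $q\ge1$ and $k$ bound the quantifier ranks and the arities in $\mathsf J$. Put $q_k=q$, $q_{j-1}=Q(q_j,k)$ and $r=q_1$. Fix $p$, take $R$ from Lemma~\ref{lem:clusters}, and let $\ell$ bound the $R$-splitter rank on $\DDD$. Let $H\in\DDD$ have $n$ vertices, and put $w=\max(2,\wcol_R(H))$.

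\smallskip\noindent\emph{The random forest.}
Run the following recursion, starting with $G=H$. Sample clusters in $G$. In each cluster $X$, choose $s_X$ so that $G[X\setminus\{s_X\}]$ has smaller splitter rank than $G$. Recurse independently on that graph, and attach the resulting forest below $s_X$. This builds a rooted forest on a subset of $V(H)$. Each of its vertices has at most $\ell$ ancestors, counting itself.

Call $v$ \emph{padded} if, in every call whose graph $G$ contains $v$, the ball of radius $r$ around $v$ in $G$ lies in a cluster. Padded vertices belong to the forest. Any $p$ vertices take part in at most $p\ell$ calls, so they are all padded with probability at least $\delta^{p\ell}$. By the union bound, the sets of padded vertices of some $\lceil\delta^{-p\ell}(p\ln n+1)\rceil$ runs form a $p$-cover. Its size is $O_\eps(n^\eps)$ by Fact~\ref{fact:sparse}(b).

Every path of length at most $r$ between padded vertices $u,v$ contains a common ancestor of $u$ and $v$. To see this, follow the calls containing $u$. As long as the path survives, it lies in the cluster $X$ containing $u$, so $s_X$ is a common ancestor. The path is hit at the latest when $s_X=u$.

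\smallskip\noindent\emph{The tree model.}
Fix one run. For padded $u,v$ and $0\le i\le\ell+1$, put $u\sim_iv$ if $u=v$ or they have at least $i$ common ancestors. Label $v$ by the rank-$r$ type in $H$ of the tuple of its ancestors, listed from the root. The number of labels is bounded.

Let $\bar a,\bar a'$ be tuples of $j\le k$ distinct padded vertices with the same pattern. Let $\bar s,\bar s'$ list their respective common ancestors; these lists have the same length $i$. We show by induction on $j$ that
\[
(H,\bar s\bar a)\equiv_{q_j}(H,\bar s'\bar a').
\]
As $q_j\ge q$, this proves that on padded vertices the relations of $\mathsf J(H)$ depend only on patterns.

For $j=1$ the claim holds by the choice of labels. For $j\ge2$, let $\bar a_1$ consist of the entries in one $\sim_{i+1}$-class, and let $\bar a_2$ consist of the others. Both are nonempty. Split $\bar a'$ in the same way. By induction, $(H,\bar s\bar a_e)\equiv_{q_{j-1}}(H,\bar s'\bar a_e')$ for $e=1,2$.

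Obtain $G$ from $H$ by marking each vertex of $\bar s$, and its neighborhood, with new colors, and then deleting all edges at $\bar s$. Obtain $G'$ from $H$ and $\bar s'$ likewise. Formulas translate between $G$ and $(H,\bar s)$ with no change of rank. The same translation works for $G'$ and $(H,\bar s')$, since $\bar s$ and $\bar s'$ have the same atomic type. An entry of $\bar a_1$ and an entry of $\bar a_2$ have exactly $\bar s$ as their common ancestors, so they are at distance more than $r\ge q_{j-1}$ in $G$. The same holds in $G'$. Lemma~\ref{lem:local} gives $(G,\bar a)\equiv_{q_j}(G',\bar a')$, which completes the induction.
\end{proof}

\section{Algorithmic aspects}\label{sec:alg}

A fixed interpretation can be evaluated in polynomial time, and it respects isomorphisms. Theorems~\ref{thm:be} and~\ref{thm:skeleton} and Proposition~\ref{pro:coding} therefore give the following.

\begin{corollary}
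For every monadically stable class $\CCC$ of relational structures, the skeleton of $\A\in\CCC$ can be computed in polynomial time. Two members of $\CCC$ are isomorphic if and only if their skeletons are. If $\CCC$ has structurally bounded expansion, then the skeletons have $O(|\A|)$ vertices and form a class of bounded expansion.
\end{corollary}

No cover or decomposition has to be supplied with the input. However, the degree of the polynomial depends on $\CCC$, whereas for graph classes of structurally bounded expansion the algorithm of~\cite{DGP} finds a sparse preimage in time $O(n^4)$.

\section{Conclusion}\label{sec:concl}

Shrubdepth covers characterize the transductions of bounded expansion classes and of nowhere dense classes in every arity. In both cases the sparse graph can be defined inside the given structure, so relations of higher arity add nothing to monadic stability up to bi-interpretation.

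The formulas defining the skeleton come from compactness, and we have no explicit bounds on them. It would be useful to have such bounds, and to compute skeletons in a running time whose exponent does not depend on the class. We also do not know whether every monadically dependent class of relational structures is a transduction of a monadically dependent class of graphs.

\appendix

\section{Proof of Lemma~\ref{lem:horizon}}

We follow the argument of~\cite{Horizons}. A formula $\alpha(\bar x,\bar y)$ has the \emph{order property} on a class if, for every $n$, some member has tuples $\bar a_s,\bar b_t$ ($s,t\le n$) such that $\alpha(\bar a_s,\bar b_t)$ holds exactly when $s\le t$. A formula $\phi(\bar x,\bar y,z)$ \emph{pre-codes} on a class if, for every $n$, some member has tuples $\bar a_s,\bar b_t$ and elements $c_{st}$ ($s,t\le n$) such that
\[
\phi(\bar a_s,\bar b_t,c_{st}),\qquad \neg\phi(\bar a_{s'},\bar b_t,c_{st})\ \text{ for }s'<s,\qquad \neg\phi(\bar a_s,\bar b_{t'},c_{st})\ \text{ for }t'>t .
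\]
By Braunfeld and Laskowski~\cite[Section~3]{BL2}, a hereditary class is monadically stable if and only if no existential formula pre-codes on it and no atomic formula has the order property on it. (We state pre-coding in its finite, bipartite form. One passes from a single sequence of tuples to this form by halving the sequence, and back by concatenating $\bar a_s$ with $\bar b_s$.)

Let $\CCC$ be hereditary with subpolynomial shrubdepth covers. Suppose that an existential formula $\phi$ pre-codes on $\CCC$. For each $(s,t)$, let $S_{st}$ consist of $\bar a_s,\bar b_t,c_{st}$ and witnesses for $\phi(\bar a_s,\bar b_t,c_{st})$. Its size is at most a constant $p$. The union of these sets induces a member of $\CCC$ with $O(n^2)$ elements. Some set $U$ of its $p$-cover contains $S_{st}$ for $n^{2-o(1)}$ pairs $(s,t)$. By the K\H ov\'ari--S\'os--Tur\'an theorem, these pairs include a product $I\times J$ with $|I|=|J|\to\infty$. In the substructure induced by $U$, the positive instances indexed by $I\times J$ keep their witnesses, and the negative instances remain false because $\phi$ is existential. So $\phi$ pre-codes on a class of bounded shrubdepth.

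Similarly, suppose that an atomic formula has the order property on $\CCC$. Restrict to the $O(n)$ elements involved, and take $p=|\bar x|+|\bar y|$. Some set of the $p$-cover contains $n^{1-o(1)}$ of the tuples $\bar a_s\bar b_s$. So the formula has the order property on a class of bounded shrubdepth.

Both conclusions are impossible, since classes of bounded shrubdepth are monadically stable by Theorem~\ref{thm:be}.\qed

\section{Proof of Lemma~\ref{lem:local}}

We use induction on $q$, with $Q(0,k)=1$. For $q\ge1$, let $d=Q(q-1,k+1)$ and $Q=4d+k+1$. By symmetry it suffices to answer a first move $c\in V(G)$ in the Ehrenfeucht--Fra\"iss\'e game.

Suppose that $c$ is within distance $3d$ of some $\bar a_i$. Choose $c'$ with $(G,\bar a_ic)\equiv_{Q-1}(G',\bar a_i'c')$. Then $c'$ is within distance $3d$ of $\bar a_i'$. After we append $c$ to $\bar a_i$ and $c'$ to $\bar a_i'$, the tuples are still at pairwise distance more than $d$, and the induction hypothesis applies.

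Otherwise it suffices to find a vertex $c'$ of the same rank-$d$ type as $c$, at distance more than $d$ from all $\bar a_i'$. We can then treat $c$ and $c'$ as new tuples. Suppose that there is no such vertex. Call a set \emph{scattered} if its vertices have this type and are at pairwise distance more than $2d$. Let $X'$ be a largest scattered set in $G'$. Each of its vertices is within distance $d$ of exactly one $\bar a_i'$. This splits $X'$ into sets $X_i'$. No entry of a tuple is within distance $d$ of two vertices of $X'$, so $|X'|\le k$.

As $Q\ge k+2d$, the graph $G$ has a scattered set $X_i$ of size $|X_i'|$ within distance $d$ of $\bar a_i$, for each $i$. The union of the sets $X_i$ and $\{c\}$ is scattered and has size $|X'|+1$. A sentence of rank at most $k+1+2d\le Q$ asserts that such a set exists. So one exists in $G'$ as well, contradicting the choice of $X'$.\qed

\end{document}
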